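\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemm}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Defi}[Prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Existence and moments of Gibbs point processes with stable interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a stable energy admits a stationary Gibbs point process as soon as its local energies converge in probability, uniformly over processes of bounded intensity. This removes the summability and linear growth conditions from a theorem of Dereudre and Vasseur. For a stable pair potential $\Phi$, the condition $\int\min(1,|\Phi|)<\infty$ is sufficient for existence, and it is necessary when $\Phi$ is isotropic and $d\ge2$. We then decide whether Ruelle's bounds on correlation functions survive without superstability. In dimension $d\le3$ they hold at every activity for every stable and lower regular potential. In each dimension $d\ge4$ there is a stable finite range potential for which no stationary Gibbs point process has a finite second moment.

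\bigskip
\noindent{\it Key words: DLR equations, stability, Ruelle bounds, thinning, branched transport.}
\end{abstract}

\section{Introduction}

A Gibbs point process is specified by the law of its points in each bounded region, given the points outside. These conditional laws are built from an energy function $H$, the basic example being the pairwise energy
\begin{equation}\label{pair}
H(\omega)=\sum_{\{x,y\}\subset\omega}\Phi(x-y).
\end{equation}
Two questions come first, in statistical physics as in spatial statistics. Does such a process exist in the whole of $\R^d$? How many points can it put in a bounded set?

Ruelle \cite{Ruelle} answered both for {\bf superstable} potentials, for which $H(\omega)\ge\sum_k(an_k^2-bn_k)$ with $a>0$, where $n_k$ is the number of points in the $k$-th unit cube. If the attractive part of $\Phi$ has an integrable decreasing majorant ({\bf lower regularity}), he showed that the correlation functions of order $n$ are bounded by $\xi^n$, uniformly in the volume. If moreover $1-e^{-\Phi}$ is integrable, a Gibbs point process exists. See \cite{KPR} for another approach.

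The natural hypothesis, however, is {\bf stability}, $H(\omega)\ge-b|\omega|$, which already makes the finite volume measures well defined. Existence is known for non-negative potentials under an integrability condition \cite[Appendix B]{Jansen}, and cluster expansions handle stable potentials at small activity (see \cite{PZ}). At arbitrary activity, the closest result to ours is due to Dereudre and Vasseur \cite{DV}. They prove existence for stable energies which are {\bf intensity regular}: the contributions of successive shells to the energy in a set $\Delta$ must be at most linear in the number of points in $\Delta$, with coefficients summable in mean. For an isotropic pair potential with profile $\phi$, they check this when
\begin{equation}\label{DVpair}
\sum_{l\ge l_0}l^{d-1}\sup_{[l,l+1]}|\phi|<\infty .
\end{equation}
Their proof uses the specific entropy, as do the results of \cite{DDG,RZ,JKSZ} on geometric and marked models. They point out that it yields only a first moment, so that Ruelle's estimates are lost. To our knowledge, it was not known whether these estimates are true for stable potentials.

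We improve both the hypothesis and the conclusion of their theorem. Theorem \ref{T1} replaces intensity regularity by convergence in probability, with no rate and no growth condition. Theorem \ref{T2} replaces \eqref{DVpair} by the integrability of $\min(1,|\Phi|)$, and shows that for isotropic potentials in dimension $d\ge2$ this is the exact condition for existence. The question of moments turns out to depend on the dimension. Theorem \ref{T3} removes superstability from Ruelle's bounds when $d\le3$. Theorem \ref{T4} shows that when $d\ge4$ even the second moment can be infinite, for all stationary Gibbs point processes of a finite range potential.

The existence proofs start from the limit process constructed in \cite{DV}. For Theorem \ref{T3} we follow Ruelle's induction, in which one empties the largest overcrowded cube. Without superstability, nothing pays for the energy of a sharp cut along the boundary of this cube. We thin the configuration gradually instead, and control the energy by a classical analogue of the IMS localization formula for Schr\"odinger operators \cite[Chapter 3]{CFKS}. The potential of Theorem \ref{T4} lets the points assemble into trees, where a vertex lying above $f$ leaves carries about $f^{2/3}$ points. A space-filling tree of this kind has bounded density when $2/3<1-1/d$, that is, when $d>3$. The exponent $1-1/d$ is the familiar threshold of branched transport \cite{Xia}.

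Section \ref{S2} contains the definitions and the four theorems, Section \ref{S3} gives examples, and Section \ref{S4} contains the proofs.

\section{Notations and results}\label{S2}

We write $\|\cdot\|$ for the supremum norm on $\R^d$, $\lambda$ for Lebesgue measure, and $\Lambda_n=\,]-n,n]^d$. A unit cube is a set $k+\,]0,1]^d$ with $k\in\Z^d$. All sets and functions are measurable, and $t^\pm=\max(\pm t,0)$.

\subsection{Finite volume measure}

Let $\Omega$ be the space of locally finite subsets of $\R^d$, with its usual $\sigma$-field. A point process is a probability measure on $\Omega$. We write $\omega_\Lambda=\omega\cap\Lambda$, $\eta\omega=\eta\cup\omega$, and $|\omega|$ for the cardinality. A function on $\Omega$ is local if it depends only on $\omega_\Lambda$ for some bounded $\Lambda$. A point process $P$ has intensity at most $\xi$ if $E_P|\omega_\Lambda|\le\xi\lambda(\Lambda)$ for all $\Lambda$.

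Fix an activity $z>0$. For bounded $\Lambda$, define the measure $\nu_\Lambda$ by
\[
\int f\,d\nu_\Lambda=\sum_{n\ge0}\frac{z^n}{n!}\int_{\Lambda^n}f(\{x_1,\dots,x_n\})\,dx_1\cdots dx_n .
\]
It is $e^{z\lambda(\Lambda)}$ times the Poisson process of intensity $z$ in $\Lambda$, and for $F\ge0$,
\begin{equation}\label{sumint}
\int\sum_{\omega'\subset\omega}F(\omega',\omega\setminus\omega')\,\nu_\Lambda(d\omega)=\iint F(\omega',\omega'')\,\nu_\Lambda(d\omega')\,\nu_\Lambda(d\omega'').
\end{equation}

\begin{Defi}
An energy function is a translation invariant map $H$ from finite configurations to $\R\cup\{+\infty\}$ such that $H(\varnothing)<\infty$ and every subset of a configuration of finite energy has finite energy. It is {\bf stable} if $H(\omega)\ge-b|\omega|$ for some $b\ge0$ and all finite $\omega$. In that case the Gibbs measure in a bounded set $\Lambda$ is
\[
P_\Lambda=Z_\Lambda^{-1}e^{-H}\nu_\Lambda,\qquad Z_\Lambda=\int e^{-H}d\nu_\Lambda .
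\]
\end{Defi}
This is the setting of \cite{DV}, where the activity is absorbed into $H$.

\subsection{Infinite volume measure}

Let $\Delta$ be bounded. An exhaustion is an increasing sequence of bounded sets $\Delta_l\supset\Delta$ with union $\R^d$. Given an exhaustion, put
\[
H^l_\Delta(\omega)=H(\omega_{\Delta_l})-H(\omega_{\Delta_l\setminus\Delta}),
\]
with the value $+\infty$ if both terms are infinite. Let $\mathcal M_\Delta(\xi)$ be the set of point processes of intensity at most $\xi$ under which, almost surely, all finite subsets of $\omega_{\Delta^c}$ have finite energy. We compare values in $\R\cup\{+\infty\}$ through the $1$-Lipschitz function $\sigma(t)=(1+e^{-t})^{-1}$, with $\sigma(+\infty)=1$.

\begin{Defi}
An energy function is {\bf regular in probability} if for every bounded $\Delta$ there are an exhaustion and a function $H_\Delta:\Omega\to\R\cup\{+\infty\}$, called the local energy, such that for every $\xi>0$,
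\[
\lim_{l\to\infty}\ \sup_{P\in\mathcal M_\Delta(\xi)}E_P\big|\sigma(H^l_\Delta)-\sigma(H_\Delta)\big|=0 .
\]
\end{Defi}

\begin{Defi}\label{Dgibbs}
A point process $P$ is a Gibbs point process if, for every bounded $\Delta$, the quantity $Z_\Delta(\omega)=\int e^{-H_\Delta(\eta\omega_{\Delta^c})}\nu_\Delta(d\eta)$ is $P$-almost surely positive and finite, and the DLR equation
\begin{equation}\label{DLR}
\int f\,dP=\int\frac1{Z_\Delta(\omega)}\int f(\eta\omega_{\Delta^c})\,e^{-H_\Delta(\eta\omega_{\Delta^c})}\,\nu_\Delta(d\eta)\,P(d\omega)
\end{equation}
holds for all $f\ge0$.
\end{Defi}

\begin{Theo}\label{T1}
Every energy function which is stable and regular in probability admits, at every activity, a stationary Gibbs point process with finite intensity.
\end{Theo}

We check in Section \ref{S3} that this strictly contains the theorem of \cite{DV}.

\subsection{Pair potentials}

A pair potential is an even function $\Phi:\R^d\to\R\cup\{+\infty\}$. It is stable if the energy \eqref{pair} is, and then $\Phi\ge-2b$ away from the origin. Its local energy is the series
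\begin{equation}\label{series}
H_\Delta(\omega)=\sum_{\{x,y\}\subset\omega,\ \{x,y\}\cap\Delta\ne\varnothing}\Phi(x-y),
\end{equation}
which is defined when its negative part converges. For a pair potential, Definition \ref{Dgibbs} includes the requirement that $H_\Delta(\eta\omega_{\Delta^c})$ be defined for $\nu_\Delta\otimes P$-almost every $(\eta,\omega)$. Thus we do not consider conditionally convergent or renormalized energies, such as those of Coulomb gases.

\begin{Theo}\label{T2}
Let $\Phi$ be a stable pair potential and let $z>0$. If
\begin{equation}\label{int}
\int_{\R^d}\min(1,|\Phi(x)|)\,dx<\infty,
\end{equation}
then there is a stationary Gibbs point process with finite intensity. Conversely, if $d\ge2$, $\Phi$ is invariant under rotations and a stationary Gibbs point process exists, then \eqref{int} holds.
\end{Theo}

For stable $\Phi$, condition \eqref{int} is equivalent to the integrability of $1-e^{-\Phi}$.

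We call $\Phi$ {\bf lower regular} if $\Phi^-(x)\le\varphi(\|x\|)$ for a bounded non-increasing function $\varphi$ with $\int_0^\infty\varphi(t)t^{d-1}dt<\infty$. The correlation function of $P_\Lambda$ at a finite set $\eta\subset\Lambda$ is
\[
\rho_\Lambda(\eta)=\frac{z^{|\eta|}}{Z_\Lambda}\int e^{-H(\eta\omega)}\,\nu_\Lambda(d\omega).
\]

\begin{Theo}\label{T3}
Let $d\le3$, let $\Phi$ be stable and lower regular, and let $z>0$. There is $\xi<\infty$ such that
\begin{equation}\label{RB}
\rho_\Lambda(\eta)\le\xi^{|\eta|}\qquad\text{for all bounded $\Lambda$ and all finite $\eta\subset\Lambda$.}
\end{equation}
If \eqref{int} also holds, there is a stationary Gibbs point process $P$ whose correlation function of order $n$ is bounded by $\xi^n$ for every $n$. In particular $E_Pe^{t|\omega_\Delta|}\le\exp(\xi\lambda(\Delta)(e^t-1))$ for all $t\ge0$ and bounded $\Delta$.
\end{Theo}

The restriction on the dimension cannot be relaxed.

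\begin{Theo}\label{T4}
Let $d\ge4$ and $z>0$. There is a stable pair potential with bounded support such that every stationary Gibbs point process $P$ of activity $z$ satisfies $E_P|\omega_{[0,1]^d}|^2=\infty$.
\end{Theo}

This potential is lower regular and satisfies \eqref{int}, so it does have a stationary Gibbs point process with finite intensity. It violates \eqref{RB}, since the passage from \eqref{RB} to infinite volume works in every dimension. It takes the value $+\infty$, and we do not know whether a bounded example exists.

\section{Examples}\label{S3}

\paragraph{Intensity regular energies.} The hypothesis of \cite{DV} is that, along an exhaustion,
\[
|H^{l+1}_\Delta(\omega)-H^l_\Delta(\omega)|\le|\omega_\Delta|\,G^l_\Delta(\omega_{\Delta^c}),
\]
where $E_PG^l_\Delta\le\alpha_l\,c(\xi)$ for all $P$ of intensity at most $\xi$, and $\sum\alpha_l<\infty$. The increments are then almost surely summable, which defines $H_\Delta$. For $P\in\mathcal M_\Delta(\xi)$ and $K>0$, splitting according to whether $|\omega_\Delta|>K$ gives
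\[
E_P|\sigma(H^l_\Delta)-\sigma(H_\Delta)|\le\frac{\xi\lambda(\Delta)}K+Kc(\xi)\sum_{j\ge l}\alpha_j .
\]
Hence $H$ is regular in probability.

\paragraph{Multi-body interaction.} Let $H(\omega)$ be the sum of $\Psi(\eta)$ over all $\eta\subset\omega$ with $2\le|\eta|\le k$, where $\Psi$ is translation invariant. Suppose that for some $a>d$,
\[
|\Psi(\eta)|\le C\diam(\eta)^{-a(|\eta|-1)}\qquad\text{when $\diam(\eta)$ is large.}
\]
Take $\Delta_l=\Lambda_l$ for $l$ large, and let $U_l=\sum_{y\in\omega\setminus\Lambda_l}(1+\|y\|)^{-a}$. If $\eta$ meets both $\Delta$ and $\Lambda_l^c$, then $\diam(\eta)\ge c_\Delta(1+\|y\|)$ for all $y\in\eta$. So the terms of the local energy which are missing from $H^l_\Delta$ have total absolute value at most $C_\Delta|\omega_\Delta|U_l(1+U_0)^{k-2}$. Uniformly on $\mathcal M_\Delta(\xi)$, the means of $|\omega_\Delta|$ and $U_0$ are bounded and the mean of $U_l$ tends to zero. Therefore $H$ is regular in probability, and Theorem \ref{T1} applies whenever $H$ is stable.

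Such energies need not be intensity regular. For the non-negative three-body potential $\Psi(\eta)=(1+\diam\eta)^{-2a}$, the increment $H^{l+1}_\Delta-H^l_\Delta$ grows quadratically in $|\omega_\Delta|$ as soon as $\omega$ meets $\Delta_{l+1}\setminus\Delta_l$. This forces $G^l_\Delta=\infty$ on that event.

\paragraph{Pairwise interaction.} Let $u\ne0$ be a continuous real function with compact support and zero integral, and let $\Phi(x)=\int u(y)u(x+y)dy$. Then
\[
2H(\omega)=\int\Big(\sum_{x\in\omega}u(y-x)\Big)^2dy-|\omega|\int u^2,
\]
so $\Phi$ is stable. Since $\int\Phi=0$, it changes sign and is not superstable. Theorem \ref{T3} gives Ruelle's bounds for it at all activities when $d\le3$. Theorems \ref{T2} and \ref{T3} still apply after adding any non-negative potential satisfying \eqref{int}. One may take the indicator of an unbounded union of thin shells of finite total volume, for which \eqref{DVpair} fails.

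The converse in Theorem \ref{T2} needs both isotropy and $d\ge2$. Let $\Phi(x)=0$ if the first coordinate $x_1$ is within $1/10$ of $\Z$, and $\Phi(x)=+\infty$ otherwise. Then \eqref{int} fails. Yet the Poisson process of intensity $z$ on $\{x:x_1\in U+\Z+[0,1/10]\}$, with $U$ uniform in $[0,1]$, is stationary and Gibbs.

\section{Proofs of the theorems}\label{S4}

\subsection{Construction of an infinite volume measure}

Put $\bar P_n=\lambda(\Lambda_n)^{-1}\int_{\Lambda_n}P_{\Lambda_n+u}\,du$. We use the following result of \cite[Section 4.1]{DV}. It rests on the compactness of entropy level sets \cite{GZ} and requires only stability.

\begin{Prop}\label{Ptight}
Let $H$ be a stable energy function. There is $\xi<\infty$ such that $E_{P_{\Lambda_n}}|\omega|\le\xi\lambda(\Lambda_n)$ for all $n$. There is a stationary point process $P$ such that, along a subsequence, $\int f\,d\bar P_n\to\int f\,dP$ for every bounded local function $f$.
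\end{Prop}

Limits in $n$ are taken along this subsequence, and $\mathcal Q$ denotes the family formed by $P$ and all the $\bar P_n$. If $f\ge0$ is an increasing limit of bounded local functions, then
\begin{equation}\label{fatou}
E_Pf\le\sup_nE_{\bar P_n}f .
\end{equation}
Each $\bar P_n$ has intensity at most $\xi$ and is carried by configurations whose finite subsets have finite energy. By \eqref{fatou}, the same holds for $P$.

\subsection{The DLR equation: Theorems \ref{T1} and \ref{T2}}

For a point process $Q$, let $Q^\Delta$ be the law of $\eta\omega_{\Delta^c}$, where $\omega$ has law $Q$ and $\eta$ is an independent Poisson process of intensity $z$ in $\Delta$.

\begin{Lemm}\label{Lcrit}
Suppose that $H_\Delta$ takes values in $\R\cup\{+\infty\}$ and that
\begin{equation}\label{crit}
\lim_{l\to\infty}\sup_{Q\in\mathcal Q}\int\big|\sigma(H^l_\Delta)-\sigma(H_\Delta)\big|\,d(Q+Q^\Delta)=0 .
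\end{equation}
Then $P$ satisfies the conditions of Definition \ref{Dgibbs} in $\Delta$.
\end{Lemm}

\begin{proof}
We use the unnormalized form of the DLR equation, which goes back to \cite{Ruelle}. Define a finite measure $Q^0\le e^{z\lambda(\Delta)}Q^\Delta$ by
\[
\int f\,dQ^0=\iint\one_{\omega_\Delta=\varnothing}\,f(\eta\omega)\,\nu_\Delta(d\eta)\,Q(d\omega).
\]
For finite $\omega$ let $H^\infty_\Delta(\omega)=\lim_lH^l_\Delta(\omega)=H(\omega)-H(\omega_{\Delta^c})$. By \eqref{crit}, $H^\infty_\Delta=H_\Delta$ almost everywhere for $\bar P_n$ and $\bar P_n^0$. If $\Lambda\supset\Delta$, then $P_\Lambda=e^{-H^\infty_\Delta}P^0_\Lambda$, which is the same as
\[
\sigma(H^\infty_\Delta)\,P_\Lambda=(1-\sigma(H^\infty_\Delta))\,P^0_\Lambda .
\]
The proportion of $u\in\Lambda_n$ with $\Lambda_n+u\supset\Delta$ tends to one. So for bounded local $f$,
\[
\int f\,\sigma(H_\Delta)\,d\bar P_n-\int f\,(1-\sigma(H_\Delta))\,d\bar P^0_n\longrightarrow0 .
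\]
With $H^l_\Delta$ in place of $H_\Delta$, the integrands are bounded and local, and the two integrals converge to the corresponding ones for $P$ and $P^0$. By \eqref{crit}, the error in this replacement tends to zero as $l\to\infty$, uniformly on $\mathcal Q$. Hence $\sigma(H_\Delta)P=(1-\sigma(H_\Delta))P^0$. Since $\sigma(H_\Delta)>0$, we obtain $P=e^{-H_\Delta}P^0$.

In particular $E_Pg=E_P[\one_{\omega_\Delta=\varnothing}Z_\Delta(\omega)g]$ for every function $g\ge0$ of $\omega_{\Delta^c}$. This shows that $0<Z_\Delta(\omega)<\infty$ almost surely. The choice $g=Z_\Delta(\omega)^{-1}\int(fe^{-H_\Delta})(\eta\omega_{\Delta^c})\nu_\Delta(d\eta)$ gives \eqref{DLR}.
\end{proof}

For $Q\in\mathcal Q$, both $Q$ and $Q^\Delta$ belong to $\mathcal M_\Delta(\max(\xi,z))$. So regularity in probability implies \eqref{crit}, and Theorem \ref{T1} is proved.

We turn to Theorem \ref{T2}. Write $\psi=\min(1,|\Phi|)$ and $h(x,\omega)=\sum_{y\in\omega}\Phi(x-y)$. By \eqref{sumint}, the measure $P_\Lambda$ satisfies the GNZ equation \cite{NZ}
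\begin{equation}\label{GNZ}
E\sum_{x\in\omega}f(x,\omega\setminus\{x\})=z\int_\Lambda E\big[f(x,\omega)e^{-h(x,\omega)}\big]dx,\qquad f\ge0 .
\end{equation}
By \eqref{sumint} and \eqref{DLR}, every Gibbs point process satisfies it with $\Lambda=\R^d$.

\paragraph{Sufficiency.} Assume \eqref{int}, so that $\kappa_l=\int_{\|x\|>l}\psi(x)dx\to0$. Given $\Delta\subset\Lambda_k$, take $\Delta_l=\Lambda_{k+l}$ and put
\[
T_l(x,\omega)=\min\Big(1,\sum_{y\in\omega,\ \|y-x\|>l}\psi(y-x)\Big),\qquad T^\Delta_l(\omega)=\sum_{x\in\omega_\Delta}T_l(x,\omega).
\]
If $T^\Delta_l<1$, the terms of \eqref{series} involving a point outside $\Delta_l$ have total absolute value at most $T^\Delta_l$, and in particular the series is defined. Set $H_\Delta=+\infty$ where it is not. Then $|\sigma(H^l_\Delta)-\sigma(H_\Delta)|\le T^\Delta_l$ almost everywhere for the measures in \eqref{crit}. It is therefore enough to show that $\int T^\Delta_l\,d(Q+Q^\Delta)\to0$ uniformly on $\mathcal Q$.

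By independence, $E_{Q^\Delta}T^\Delta_l\le z\lambda(\Delta)\xi\kappa_l$. To treat $Q$ itself we use stability once more. Let $E$ denote expectation under $P_{\Lambda_n}$. Since $t^+e^{-t}\le1$, equation \eqref{GNZ} gives $E\sum_xh(x,\omega\setminus\{x\})^+\le z\lambda(\Lambda_n)$. Since $\sum_xh(x,\omega\setminus\{x\})=2H(\omega)\ge-2b|\omega|$, it follows that
\[
E\sum_{x\in\omega}h(x,\omega\setminus\{x\})^-\le(z+2b\xi)\lambda(\Lambda_n).
\]
Let $M>0$. We use this bound for the points with $h<-M$, and \eqref{GNZ} for the others:
\[
\frac1{\lambda(\Lambda_n)}E\sum_{x\in\omega}T_l(x,\omega)\le\frac{z+2b\xi}M+ze^M\xi\kappa_l .
\]
After averaging over translations, $E_{\bar P_n}T^\Delta_l$ is at most $\lambda(\Delta)$ times the right side. By \eqref{fatou}, so is $E_PT^\Delta_l$. We conclude by letting $l\to\infty$ and then $M\to\infty$.

\paragraph{Necessity.} We adapt the spectral argument used for distances in sets of positive density \cite{FKW}. Let $P$ be any stationary Gibbs point process and let $S(\omega)=\sum_{y\in\omega}\psi(y)$. By stationarity, the negative part of $h(0,\omega)$ converges almost surely, so $S<\infty$ almost surely on $\{h(0,\omega)<\infty\}$. This event has positive probability: otherwise \eqref{GNZ} would give $\omega=\varnothing$ almost surely, whereas $h(0,\varnothing)=0$. Choose $M$ such that $A=\{h(0,\omega)\le M,\ S(\omega)\le M\}$ has positive probability, and put $c(y)=P(\omega\in A,\ \omega-y\in A)$. By \eqref{GNZ},
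\begin{equation}\label{nec}
M+1\ge E_P\sum_{y\in\omega}\psi(y)\one_{S(\omega\setminus\{y\})\le M}\ge ze^{-M}\int\psi(y)c(y)\,dy .
\end{equation}
The function $c$ is continuous and positive definite, so it is the Fourier transform of a finite measure $m$. The mean ergodic theorem gives $m(\{0\})\ge P(A)^2>0$. For $d\ge2$, the Fourier transform of the uniform measure on the Euclidean unit sphere vanishes at infinity. By dominated convergence, the mean of $c$ over the sphere of radius $r$ tends to $m(\{0\})$ as $r\to\infty$. Since $\psi$ is radial and bounded, \eqref{nec} implies $\int\psi<\infty$. This proves Theorem \ref{T2}.

\subsection{Ruelle's bounds: Theorem \ref{T3}}

With $a_\ell=\varphi(\ell-1)-\varphi(\ell)\ge0$, lower regularity gives
\begin{equation}\label{layers}
\Phi^-(x)\le\sum_{\ell\ge1}a_\ell\one_{\|x\|\le\ell},\qquad\sum_{\ell\ge1}a_\ell\ell^d<\infty .
\end{equation}
Let $D,K\ge1$ be parameters. Let $\eta$ and $\omega$ be disjoint finite configurations, and $\gamma=\eta\omega$. A point of $\gamma$ is \emph{heavy} if it belongs to $\eta$ or lies in a unit cube containing more than $K$ points of $\omega$. The other points are \emph{light}. A \emph{scale} is a number $r\in\{1,2,4,\dots\}$. Put
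\[
W_r=\#\{\text{light points in }\Lambda_r\}+D\,\#\{\text{heavy points in }\Lambda_r\}.
\]
Thus $W_r=D|\eta_{\Lambda_r}|+w_r(\omega)$, where $w_r(\omega)$ depends only on $\omega_{\Lambda_r}$. The scale $r$ is \emph{crowded} if $W_r>Dr^d$.

The next lemma is the only place where the dimension matters. It is essential that $C_1$ does not depend on $D$ or $K$.

\begin{Lemm}\label{Lcut}
Let $d\le3$. There are a constant $C_1=C_1(\Phi)$ and a scale $r_0=r_0(\Phi,D,K)$ with the following property. Suppose that $H(\gamma)<\infty$, that $r\ge r_0$ is a scale, and that no scale larger than $r$ is crowded. Then there is $\gamma'$ such that
\[
\gamma_{\Lambda_r}\subset\gamma'\subset\gamma_{\Lambda_{2r}}\qquad\text{and}\qquad H(\gamma\setminus\gamma')\le H(\gamma)+C_1Dr^d .
\]
\end{Lemm}

\begin{proof}
In this proof $C$ depends only on $d$. For $t\ge r$, the scale in $]t,2t]$ is not crowded. Hence
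\begin{equation}\label{count}
\{\|x\|\le t\}\text{ contains at most $D(2t)^d$ points and $(2t)^d$ heavy points.}
\end{equation}

\emph{Step 1: the cutoff.} Let $\mu$ be the sum of the Dirac masses at $\|x\|$ over the heavy points with $\|x\|\le3r$. Its mass is at most $(6r)^d$. By the Hardy--Littlewood maximal inequality on $\R$, there is a set $G\subset[r,2r]$ of length $|G|\ge r/2$ such that
\begin{equation}\label{HL}
\mu([t-\ell,t+\ell])\le C\ell r^{d-1}\qquad\text{for all }t\in G,\ \ell>0 .
\end{equation}
Put
\[
\theta_x=\frac\pi2\,\frac{|G\cap[\|x\|,\infty[\,|}{|G|}.
\]
This function equals $\pi/2$ on $\Lambda_r$, vanishes for $\|x\|\ge2r$, and is $(\pi/r)$-Lipschitz.

\emph{Step 2: two thinnings.} Let $\gamma_1$ be obtained by keeping each $x\in\gamma$ independently with probability $\cos\theta_x$. Define $\gamma_2$ likewise with $\sin\theta_x$. Then
\[
EH(\gamma_1)+EH(\gamma_2)=\sum_{\{x,y\}\subset\gamma}\cos(\theta_x-\theta_y)\,\Phi(x-y).
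\]
By stability, $H(\gamma_2)\ge-b|\gamma_{\Lambda_{2r}}|\ge-bD(2r)^d$. Using $0\le1-\cos t\le t^2$ and \eqref{layers}, we get
\begin{equation}\label{IMS}
EH(\gamma_1)\le H(\gamma)+bD(2r)^d+\sum_{\ell\ge1}a_\ell S_\ell,\qquad S_\ell=\sum_{\substack{\{x,y\}\subset\gamma\\ \|x-y\|\le\ell}}(\theta_x-\theta_y)^2 .
\end{equation}

\emph{Step 3: the error.} Every pair contributing to $S_\ell$ has a point of norm less than $2r$. If $\ell>r$, the other point has norm at most $3\ell$, and \eqref{count} gives $S_\ell\le CD^2r^d\ell^d$.

Let $\ell\le r$, so that both points have norm at most $3r$. There are at most $K(2\ell+1)^d$ light points within distance $\ell$ of a given point. So the pairs containing a light point contribute at most $CDKr^d\ell^d(\ell/r)^2$. For two heavy points with $\|x\|\le\|y\|$ and $\|x-y\|\le\ell$, we write
\[
(\theta_x-\theta_y)^2\le\frac{\pi^2\ell}{r^2}\int_G\one_{\|x\|\le t\le\|y\|}\,dt .
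\]
By \eqref{HL}, these pairs contribute at most
\[
\frac{\pi^2\ell}{r^2}\int_G\mu([t-\ell,t+\ell])^2dt\le C\ell^3r^{2d-3}=Cr^d\ell^d\Big(\frac\ell r\Big)^{3-d}\le Cr^d\ell^d,
\]
because $d\le3$. Altogether,
\[
\sum_\ell a_\ell S_\ell\le Cr^d\sum_\ell a_\ell\ell^d+C(D^2+DK)\,r^d\sum_\ell a_\ell\ell^d\min(1,\ell/r)^2 .
\]
By dominated convergence, the last term is at most $r^d$ for $r\ge r_0(\Phi,D,K)$. By \eqref{IMS}, some realization of $\gamma_1$ then satisfies $H(\gamma_1)\le H(\gamma)+C_1Dr^d$. Take $\gamma'=\gamma\setminus\gamma_1$.
\end{proof}

\paragraph{Choice of the constants.} Put $u=C_1+1$ and
\[
D=2+2^d\log2+4^d\log\big(1+\exp(ze^u)\big).
\]
Choose $K$ such that $\sum_{n>K}(ze^{uD})^n/n!\le1$. Factorizing over unit cubes, we have
\begin{equation}\label{expmom}
\int e^{uw_r}\,d\nu_{\Lambda_{2r}}\le\big(1+\exp(ze^u)\big)^{(4r)^d}.
\end{equation}
Let $r_0$ be given by Lemma \ref{Lcut}. Finally put $C_2=D(2r_0)^d\sum_\ell a_\ell\ell^d$ and $\zeta=\max(e^{uD},2e^{C_2})$.

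\paragraph{The induction.} We show by induction on $|\eta|$, for all bounded $\Lambda$ at once, that
\begin{equation}\label{ind}
\int e^{-H(\eta\omega)}\,\nu_\Lambda(d\omega)\le\zeta^{|\eta|}Z_\Lambda .
\end{equation}
This is \eqref{RB} with $\xi=z\zeta$. It is an equality for $\eta=\varnothing$. Otherwise we translate $\eta$ and $\Lambda$ so that $0\in\eta$. We may restrict the integral to those $\omega$ which are disjoint from $\eta$ and satisfy $H(\gamma)<\infty$, where $\gamma=\eta\omega$.

If no scale $r\ge r_0$ is crowded, then $\{\|y\|\le\ell\}$ contains at most $D(2r_0\ell)^d$ points for each $\ell\ge1$. By \eqref{layers}, $H(\gamma)\ge H(\gamma\setminus\{0\})-C_2$. These $\omega$ contribute at most $e^{C_2}\zeta^{|\eta|-1}Z_\Lambda\le\frac12\zeta^{|\eta|}Z_\Lambda$.

Otherwise, as $\gamma$ is finite, there is a largest crowded scale $r\ge r_0$. Apply Lemma \ref{Lcut} and multiply by $e^{u(W_r-Dr^d)}\ge1$. This gives
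\[
e^{-H(\eta\omega)}\le e^{-Dr^d+uD|\eta_{\Lambda_r}|}\sum_{\eta'}\ \sum_{\omega'\subset\omega_{\Lambda_{2r}}}e^{uw_r(\omega')}\,e^{-H((\eta\setminus\eta')(\omega\setminus\omega'))},
\]
where $\eta'$ ranges over the sets with $\eta_{\Lambda_r}\subset\eta'\subset\eta_{\Lambda_{2r}}$. These sets are non-empty. If this case occurs for some $\omega$, there are at most $2^{(2r)^d}$ of them, because $2r$ is not crowded. We integrate using \eqref{sumint}, \eqref{expmom} and the induction hypothesis. The scale $r$ contributes at most
\[
e^{-Dr^d}\,2^{(2r)^d}\big(1+\exp(ze^u)\big)^{(4r)^d}\,\big(e^{uD}/\zeta\big)^{|\eta_{\Lambda_r}|}\,\zeta^{|\eta|}Z_\Lambda\le e^{-2r^d}\zeta^{|\eta|}Z_\Lambda .
\]
Since $\sum_{r\ge1}e^{-2r^d}<1/2$, we obtain \eqref{ind}.

\paragraph{Conclusion.} By \eqref{RB}, the $k$-th factorial moment measure of each $\bar P_n$ is at most $\xi^k$ times Lebesgue measure. By \eqref{fatou} the same holds for the limit $P$, which is a Gibbs point process under \eqref{int}. The exponential moment bound follows by expanding $(1+(e^t-1))^{|\omega_\Delta|}$. This proves Theorem \ref{T3}.

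\subsection{Infinite second moment: Theorem \ref{T4}}

Let $d\ge4$. A dilation of space multiplies the activity by a constant, so it suffices to treat one value of $z$, which we take large. Constants $C$ do not depend on $z$.

We construct a potential whose pressure drops by at least $2^{-m}$ under a finite range perturbation of size $4^{-m}$, for every $m$. This is incompatible with a finite second moment. The points will form trees, and the perturbation will act only on the bond which closes the top of a tree.

\paragraph{Step 1: the potentials.} A \emph{type} $\tau$ consists of a colour in $(\Z/4\Z)^d$ and of distinct directions in $\{\pm e_1,\dots,\pm e_d\}$, each labelled upward or downward. We allow the four kinds of type below, and attach to each two positive or zero coefficients $\alpha_\tau,\beta_\tau$.
\[
\begin{array}{l|c|c|l}
\text{kind}&\text{upward}&\text{downward }(q_\tau)&\text{coefficients}\\ \hline
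\text{leaf}&1&0&\alpha_\tau=1,\ \beta_\tau=0\\
\text{line}&1&1&\alpha_\tau=\beta_\tau\\
\text{fork}&1&2&\alpha_\tau=2^{2/3}\beta_\tau\\
\text{cap}&0&1&\alpha_\tau=0,\ \beta_\tau=1
\end{array}
\]
They are normalized by $\alpha_\tau^2+q_\tau\beta_\tau^2=1$. Note that $\alpha_\tau^2\ge1/2$ except for caps.

We encode types by small displacements. Choose numbers $o_\tau\in\,]0,1/100[$, linearly independent over $\mathbb Q$. Let $X$ be the set of points $k+o_\tau e_1$ such that $k\in\Z^d$ is congruent modulo $4$ to the colour of $\tau$. We call $k$ the site and $\tau$ the type of this point. Let $V$ be the finite symmetric set of differences $x'-x$ of points of $X$ whose sites satisfy $1\le\|k'-k\|\le3$. Two such points have different colours, hence different types $\tau\ne\tau'$. So the vector $x'-x$ determines $k'-k$, $\tau$ and $\tau'$.

We say that $x'$ is a \emph{parent} of $x$, and $x$ a \emph{child} of $x'$, if $k'-k$ is the upward direction of $\tau$ and $k-k'$ is a downward direction of $\tau'$. We exclude the case where $\tau$ is a leaf and $\tau'$ a cap. The two vectors $v=\pm(x'-x)$ are then called \emph{bonds}, with strength $J_v=2\alpha_\tau\beta_{\tau'}$. They are \emph{leaf bonds} if $\tau$ is a leaf, and \emph{cap bonds} if $\tau'$ is a cap.

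Fix $\delta\in\,]0,1/100[$ such that every non-zero sum of at most three elements of $V$ has norm larger than $10\delta$. Let $z$ be so large that $\eps=z^{-1/d}\le\delta$. Put
\[
s(w)=\big(1+\log(\eps/\|w\|)\big)^{-1/2}\quad\text{for }0<\|w\|\le\eps,\qquad s(0)=0 .
\]
For an even function $g$ with $0\le g\le s$, define
\[
\Phi_g(x)=\begin{cases}
2&\text{if }\|x\|\le\delta,\\
-J_v&\text{if $\|x-v\|\le\delta$ and $v$ is a leaf bond},\\
-J_v+g(x-v)&\text{if $\|x-v\|\le\eps$ and $v$ is a cap bond},\\
-J_v&\text{if $\|x-v\|\le\eps$ and $v$ is another bond},\\
0&\text{if $\|x-v\|\le\delta$ and $v\in V$ is not a bond},\\
0&\text{if }\|x\|>7/2,\\
+\infty&\text{otherwise.}
\end{cases}
\]

\paragraph{Step 2: stability.} We begin with a property of $V$.

\begin{Lemm}\label{Lemb}
Let $Y$ be a finite set whose non-zero differences all lie in $V$. Then some map $y\mapsto x\pm y$ sends $Y$ into $X$. If $|Y|\ge3$, the sign and the types of the images do not depend on the choice of this map.
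\end{Lemm}

\begin{proof}
We may assume $0\in Y$. Write the other points as $y_i=k_i+(o_{\tau'_i}-o_{\tau_i})e_1$, with $\tau_i\ne\tau'_i$. For $i\ne j$ we have $y_i-y_j\in V$. By linear independence, exactly one of the equalities $\tau_i=\tau_j$ and $\tau'_i=\tau'_j$ holds. If $\tau_1=\tau_2$, then $\tau_i\ne\tau_1$ would force $\tau'_1=\tau'_i=\tau'_2$, which is impossible; the case $\tau'_1=\tau'_2$ is symmetric. So either all the $\tau_i$ are equal or all the $\tau'_i$ are equal, and not both if $|Y|\ge3$. Now let $x\in X$. We have $x+Y\subset X$ if and only if all the $\tau_i$ equal the type of $x$, and then $x+y_i$ has type $\tau'_i$. The same holds for $x-Y$ with $\tau_i$ and $\tau'_i$ exchanged.
\end{proof}

Let $\omega$ be a finite configuration of finite energy for $\Phi_g$. Distances in $]\delta,2\delta]$ are forbidden, so $\|x-y\|\le\delta$ is an equivalence relation on $\omega$. We call its classes \emph{clusters}. In each cluster $A$ choose a point $x_A$, its centre, and put $n_A=|A|$. If $\|x_B-x_A\|\le7/2$, then $x_B-x_A$ is within $\delta$ of a unique $v_{AB}\in V\cup\{0\}$. By the choice of $\delta$, we have $v_{AB}+v_{BB'}=v_{AB'}$ whenever the three vectors are defined.

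Say that $A$ and $B$ are \emph{linked} if $v_{AB}$ is a bond. All differences between a point of $B$ and a point of $A$ are within $2\delta$ of $x_B-x_A$. So clusters which are not linked do not interact, and for linked clusters all these differences lie in the allowed neighbourhood of $v_{AB}$.

For a link $AB$, consider $A$, $B$ and all clusters linked to one of them. Their centres are at mutual distance at most $3.06$. So Lemma \ref{Lemb} applies to the vectors $v_{AB'}$, with $B'$ in this family, and assigns a sign and types to the family. The families of two links $AB$ and $AB'$ share the three clusters $A,B,B'$. They therefore have the same sign and give the same type to $A$. In this way all clusters in a connected component of size at least three receive a type. In a component of size two we fix one of the possible maps, and we declare an isolated cluster to be a leaf.

Each link now joins a child to a parent. Distinct neighbours $B,B'$ of $A$ use distinct directions, since $v_{AB'}-v_{AB}\in V$. So $A$ has at most one parent and at most $q_A$ children. A cap $A$ has no parent and exactly one child, denoted $A^-$. All this structure depends only on the centres.

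For a cluster $A$ which is not a cap, put $y_A=\alpha_An_A$. Put $y'_A=\beta_Bn_B$ if $A$ has a parent $B$. Otherwise put $y'_A=0$ and call $A$ an \emph{orphan}. Let $\Gamma\ge0$ be the sum of the terms $g(\cdot)$ in the energy. Since $\alpha_A^2+q_A\beta_A^2=1$,
\begin{equation}\label{squares}
H(\omega)=\sum_An_A(n_A-1)-2\sum_{A\text{ not a cap}}y_Ay'_A+\Gamma\ \ge\ \mathcal E-|\omega|+\Gamma,
\end{equation}
where $\mathcal E=\sum_{A\text{ not a cap}}(y_A-y'_A)^2$. Hence $\Phi_g$ is stable, with $b=1$.

Write $Z^g_\Lambda\ge1$ for its partition function. Packing a large cube with translates of $\Lambda_n$ at mutual distance $4$ shows that the pressure exists and satisfies
\begin{equation}\label{pressure}
p(g):=\lim_{n\to\infty}\frac{\log Z^g_{\Lambda_n}}{(2n)^d}=\sup_n\frac{\log Z^g_{\Lambda_n}}{(2n+4)^d}<\infty .
\end{equation}

\paragraph{Step 3: an upper bound for $g=s$.} We prove that
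\begin{equation}\label{upper}
p(s)\le C(\log z)^3 .
\end{equation}
For $y,y'\ge0$, convexity gives $y^{3/2}-y'^{3/2}\le\frac32\sqrt y\,(y-y')\le(y-y')^2+y$. We sum this over the clusters which are not caps. Since $\alpha^{3/2}=q\beta^{3/2}$ for lines and forks,
\[
\mathcal E+|\omega|\ge\sum_A\big(\alpha_A^{3/2}-q_A\beta_A^{3/2}\big)n_A^{3/2}=\sum_{\text{leaves}}n_A^{3/2}-\sum_{\text{caps}}n_A^{3/2}.
\]
Keeping only some of the squares in $\mathcal E$, we also have
\[
\mathcal E\ge\frac12\sum_{\text{orphans}}n_A^2+\sum_{\text{caps}}\big((n_A-n_{A^-})^+\big)^2 .
\]
We insert the average of these two bounds in \eqref{squares}:
\begin{equation}\label{Hlow}
H(\omega)\ge\Gamma-2|\omega|+\frac14\sum_{\substack{\text{leaves or}\\ \text{orphans}}}n_A^{3/2}+\frac12\sum_{\text{caps}}\Big[\big((n_A-n_{A^-})^+\big)^2-n_A^{3/2}\Big].
\end{equation}

By \eqref{sumint}, we may bound $Z^s_\Lambda$ as follows. We sum over the number $m$ of clusters and integrate the centres against $z^m\,dx_1\cdots dx_m/m!$. We then sum over the sizes $n_A\ge1$, and integrate the other $n_A-1$ points of each cluster against $z\,dx$, with a factor $1/(n_A-1)!$. Fix the centres, hence the types and the links, and fix the sizes. We use \eqref{Hlow} and consider three kinds of cluster.

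We first integrate the non-central points $x$ of each cap $A$. Put $n=n_A$, $n'=n_{A^-}$ and $v=v_{A^-A}$. By H\"older's inequality, each such point contributes, together with its share of $e^{-\Gamma}$, at most
\[
z\int\prod_{y\in A^-}e^{-s(x-y-v)}\one_{\|x-y-v\|\le\eps}\,dx\le z\int_{\|w\|\le\eps}e^{-n's(w)}dw\le Ce^{-n'^{2/3}} .
\]
For the last inequality, split the integral at $\|w\|=\eps\exp(1-n'^{2/3})$ and use $z\eps^d=1$. So the cap contributes at most
\[
\frac{C^n}{(n-1)!}\exp\Big(\tfrac12n^{3/2}-\tfrac12\big((n-n')^+\big)^2-(n-1)n'^{2/3}\Big).
\]
The exponent is bounded above: its second term dominates the first when $n'\le n/2$, and its third term does when $n'>n/2$.

A line or fork which is not an orphan is joined to its parent by a bond of tolerance $\eps$. Its points therefore lie in a cube of volume $2^d/z$ determined by the centres. If its size is $n$, it contributes at most $C^n/(n-1)!$.

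The points of a leaf or an orphan lie within $\delta$ of its centre. If its size is $n$, it contributes at most
\[
\frac{z^ne^{2n-n^{3/2}/4}}{(n-1)!}\le\frac{e^{2n}}{(n-1)!}\,e^{C(\log z)^3}.
\]

Summing over the sizes gives at most $e^{Cm(\log z)^3}$. The centres are $\delta$-separated, so $m\le C\lambda(\Lambda)$ when $\Lambda$ is one of the cubes $\Lambda_N$. Thus
\[
Z^s_\Lambda\le\sum_{m\le C\lambda(\Lambda)}\frac{\lambda(\Lambda)^m}{m!}\,z^me^{Cm(\log z)^3}\le\exp\big(C\lambda(\Lambda)(\log z)^3\big),
\]
with a larger constant in the last expression. This is \eqref{upper}.

\paragraph{Step 4: a lower bound.} Suppose that $g$ vanishes on a non-empty open subset of $\{\|w\|<\eps/4\}$. We prove that for every integer $L\ge1$,
\begin{equation}\label{lower}
p(g)\ge2^{-d}L\big(\log z-C\log(2L)\big),
\end{equation}
where $C$ depends neither on $g$ nor on the open set.

We use the $d$-dimensional version of the classical H-tree. Let $\mathcal T_0=\{0\}$. For $j=da+i$ with $a\ge0$ and $1\le i\le d$, let $\mathcal T_j$ consist of the lattice path from $-2^ae_i$ to $2^ae_i$ and of the two translates $\mathcal T_{j-1}\pm2^ae_i$. On $\mathcal T_{j-1}$ the $i$-th coordinate is at most $2^a-1$ in absolute value. So the two translates are disjoint, and the root $0$ is the only vertex of $\mathcal T_j$ whose $i$-th coordinate vanishes. The latter property at the previous stage shows that the path meets the translates only at their roots. Hence $\mathcal T_j$ is a tree in $\Z^d$ with $2^j$ leaves.

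Take $N=da$ with $a\ge1$, and attach to the root of $\mathcal T_N$ the new vertex $e_1$, which will be the cap. Orient all edges towards it. Give each vertex $k$ the type defined by its class modulo $4$ and by the directions of its edges, and let $x_k$ be the corresponding point of $X$. Then $x_{k'}-x_k$ is a bond exactly when $kk'$ is an edge.

Let $f_k$ be the number of leaves below $k$, with $f_k=1$ for a leaf. Put $h_k=f_k^{2/3}/\alpha_k$, except that $h_k=f_k^{2/3}$ for the cap. Then $h_k\ge1$, with equality at the leaves, and
\begin{equation}\label{zero}
\alpha_kh_k=\beta_{k'}h_{k'}\qquad\text{whenever $k'$ is the parent of $k$.}
\end{equation}
For $0\le j\le N$, at most $2^{N-j}2^{j/d}$ vertices have $f_k=2^j$. Since $d\ge4$,
\begin{equation}\label{mass}
\sum_kh_k\log(2h_k)\le C2^N\sum_{j\ge0}(j+1)\,2^{-j(1/3-1/d)}\le C2^N .
\end{equation}
In particular the tree has at most $C2^N$ vertices.

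Consider the configurations having $n_k=\lceil Lh_k\rceil$ points in a cube attached to each vertex $k$, and no other point. This cube is centred at $x_k$. It has side $\delta$ for a leaf and side $\eps$ otherwise, except at the root and at the cap. For these two we take smaller cubes, inside those of side $\eps$, so that the term $g$ vanishes between them. By the assumption on $g$, this can be done with a side independent of $N$. All the cubes lie in $\Lambda_{2^a}$, which has volume $2^{d+N}$. By \eqref{zero}, these configurations have energy
\[
\sum_{k'\text{ parent of }k}(\alpha_kn_k-\beta_{k'}n_{k'})^2-\sum_kn_k\le C2^N,
\]
since each square is at most one. Their $\nu_{\Lambda_{2^a}}$-measure is $\prod_k(z\lambda_k)^{n_k}/n_k!$, where $\lambda_k$ is the volume of the cube at $k$. Using $z\eps^d=1$, $n!\le n^n$ and \eqref{mass}, we find
\[
\log Z^g_{\Lambda_{2^a}}\ge2^NL\log(z\delta^d)-C2^NL\log(2L)-C'L\,2^{2N/3}.
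\]
The last term accounts for the root and the cap, and $C'$ depends on $g$ and $z$ but not on $N$. Dividing by $2^{d+N}$ and letting $N\to\infty$ gives \eqref{lower}.

\paragraph{Step 5: the choice of $g$.} Take $L=\lceil(\log z)^3\rceil$. By \eqref{upper} and \eqref{lower}, we can fix $z$ so large that
\begin{equation}\label{gap}
p(g)\ge p(s)+1\qquad\text{for every $g$ as in Step 4.}
\end{equation}
Choose disjoint non-empty open symmetric sets $U_m\subset\{\|w\|<\eps/4\}$, $m\ge1$, with $s\le4^{-m}$ on $U_m$. Starting from $g_0=s$, we define $g_m=g_{m-1}-t_m\,s\one_{U_m}$, where $t_m\in[0,1]$ is chosen so that
\[
p(g_m)=p(s)+1-2^{-m}.
\]
This is possible by the intermediate value theorem. Indeed, by \eqref{pressure}, the map $t\mapsto p(g_{m-1}-ts\one_{U_m})$ is a finite-valued supremum of continuous convex functions on $[0,1]$. It is thus convex and lower semicontinuous, hence continuous on $[0,1]$. Its value at $0$ is $p(s)+1-2^{1-m}$, and its value at $1$ is at least $p(s)+1$ by \eqref{gap}.

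Let $g$ be the decreasing limit of the $g_m$. Then $p(g)\ge\sup_mp(g_m)=p(s)+1$, so for all $m$,
\begin{equation}\label{steep}
0\le g_m-g\le4^{-m}\qquad\text{and}\qquad p(g)-p(g_m)\ge2^{-m}.
\end{equation}

\paragraph{Conclusion.} Suppose that $P$ is a stationary Gibbs point process for $\Phi_g$ with $M=E_P|\omega_{[0,1]^d}|^2<\infty$. Let $\Lambda=\Lambda_n$ with $n>4$. Write $H_\Lambda(\omega)=H(\omega_\Lambda)+I(\omega)$, where $I$ is the interaction between $\omega_\Lambda$ and $\omega_{\Lambda^c}$. Let $R(\omega)\ge0$ be the sum of the terms $g_m-g$ over the pairs of $\omega_\Lambda$, so that $H(\omega_\Lambda)+R(\omega)$ is the energy of $\omega_\Lambda$ for $\Phi_{g_m}$. The range is less than $4$ and $\Phi_g\ge-2$. So stationarity and the Cauchy--Schwarz inequality give
\[
E_PI^-\le CMn^{d-1},\qquad E_PR\le CM4^{-m}n^d .
\]
Points in $\Lambda_{n-4}$ do not interact with $\Lambda^c$, so $Z_\Lambda(\omega)\ge Z^g_{\Lambda_{n-4}}$. Apply \eqref{DLR} to $f=Z_\Lambda(\omega)e^{-I^--R}$. Since $I+I^-\ge0$, and by Jensen's inequality,
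\[
Z^{g_m}_{\Lambda_n}\ge E_P\big[Z_\Lambda(\omega)e^{-I^--R}\big]\ge Z^g_{\Lambda_{n-4}}\exp\big(-E_PI^--E_PR\big).
\]
Taking logarithms, dividing by $(2n)^d$ and letting $n\to\infty$, we get $p(g)-p(g_m)\le CM4^{-m}$. For large $m$ this contradicts \eqref{steep}. Theorem \ref{T4} is proved.

\end{document}
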